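\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Mat}{\mathsf{Mat}}
\newcommand{\VSKEW}{\mathrm{VSKEW}_{\mathrm{nc}}}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{Linear grammars, skew circuits, and border complexity}
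\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Noncommutative algebraic branching programs are governed by ranks of matrices. As a result their equivalence can be tested by linear algebra, and approximations do not make them smaller. If a program may append letters at both ends of a word, it becomes a weighted linear context-free grammar, or in the acyclic case a noncommutative skew circuit, and the rank characterization is lost.

We recover both consequences for this model. Over any field, two inequivalent linear grammars with $s$ nonterminals in normal form differ on a word of length $O(s^3)$. Over the rationals and over finite fields, equivalence is decidable in deterministic polynomial time. This settles the equivalence problem for unambiguous linear context-free grammars, and it derandomizes white-box identity testing for noncommutative skew circuits. We also prove that noncommutative skew circuits are closed under approximation, up to a polynomial increase in size. The proofs move the approximation parameter by changes of basis over a division ring of generic matrices.
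\end{abstract}

\section{Introduction and Results}

In a linear context-free grammar every rule has at most one nonterminal on its right-hand side, so a word grows from its two ends towards a center. We use the weighted version in matrix form. Let $\IF$ be a field and $X$ an alphabet of $n$ noncommuting letters. A \emph{linear grammar of size $s$} consists of a row $\alpha\in\IF^{1\times s}$, a column $\beta\in\IF^{s}$, and matrices $L_y,R_y\in\IF^{s\times s}$ for $y\in X$. Exactly one column $g$ of $s$ formal power series in $X$ satisfies
\begin{equation}\label{eq:grammar}
g=\beta+\sum_{y\in X}\big(y\,L_y\,g+R_y\,g\,y\big),
\end{equation}
and the grammar \emph{computes} $f=\alpha g$. The $(i,j)$ entries of $L_y$ and $R_y$ are the weights of the rules $i\to y\,j$ and $i\to j\,y$, and $\beta_i$ is the weight of the rule that erases $i$. Thus the coefficient $f[w]$ of a word $w$ is the total weight of its derivations. Two grammars are \emph{equivalent} if they compute the same series. A grammar is \emph{acyclic} if all $L_y$ and $R_y$ are strictly upper triangular. It then computes a polynomial of degree less than $s$.

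If all $R_y$ vanish, we have a weighted automaton, and in the acyclic case an algebraic branching program (ABP). For these, the minimal size is given by matrix ranks \cite{Sch61,Nis91}. Hence equivalence can be tested in polynomial time \cite{Tze92,RS05}, and, as Forbes observed, approximations do not reduce the width of an ABP. Bl\"aser, Ikenmeyer, Mahajan, Pandey, and Saurabh \cite{BIMPS20} showed that this closure property is delicate: it fails for trace ABPs. They also gave a second mechanism for closure. In a monotone ABP, the poles in the approximation parameter $\eps$ can be removed by repeatedly rescaling the edges around a set of vertices.

We use ranks over a division ring and, for closure, a rescaling by powers of $\eps$ analogous to that of \cite{BIMPS20}. This gives results on two problems for two-sided models.

\subsection*{Linear grammars}

Whether equivalence of unambiguous context-free grammars is decidable is a classical open problem, and so is its weighted form, \emph{multiplicity equivalence}; see \cite{FJKW14,BCNSW23}. To our knowledge, both were open already for linear grammars. The difficulty is that a word does not reveal its center, so derivations with different centers can cancel. We solve the linear case.

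\begin{theorem}\label{thm:short}
Let $\IF$ be any field. If a linear grammar of size $s$ computes $f\neq0$, then $f[w]\ne0$ for a word $w$ of length at most $s+\frac12s(s+1)(s+2)$.
\end{theorem}

The difference of two series is computed by the direct sum of their grammars, so Theorem~\ref{thm:short} already makes equivalence decidable. Its proof also gives an efficient algorithm.

\begin{theorem}\label{thm:ptime}
Over $\IQ$ and over finite fields, equivalence of linear grammars is decidable in deterministic polynomial time.
\end{theorem}

An unambiguous grammar with unit weights computes the characteristic series of its language.

\begin{corollary}
Whether two unambiguous linear context-free grammars generate the same language is decidable in deterministic polynomial time.
\end{corollary}

Without unambiguity, language equivalence of linear grammars is undecidable \cite{BB74}.

We treat Theorem~\ref{thm:short} as a statement about approximation. After scaling every letter by $\eps$, a series without words shorter than $\ell$ approximates zero to order $\eps^\ell$. A change of basis without poles moves almost this entire power of $\eps$ into one column of an auxiliary matrix. The minors of that matrix have small degree, which bounds $\ell$.

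\subsection*{Noncommutative skew circuits}

A noncommutative circuit is \emph{skew} if every product gate has an argument that is a letter or a constant. Skew circuits and acyclic linear grammars simulate each other with polynomial overhead. They are exponentially stronger than noncommutative ABPs, as the sum of all palindromes of a given length shows \cite{Nis91}. Theorem~\ref{thm:ptime} gives:

\begin{corollary}
Over $\IQ$ and over finite fields, one can decide in deterministic polynomial time whether a given noncommutative skew circuit computes zero.
\end{corollary}

Now let $\IF=\IC$, and let $\sk(f)$ be the least size of an acyclic linear grammar for the polynomial $f$. The \emph{border complexity} $\underline{\sk}(f)$ is the least size of an acyclic linear grammar over $\IC((\eps))$ that computes a polynomial $f'$ with coefficients in $\IC[[\eps]]$ and $f'|_{\eps=0}=f$. As usual, this agrees with the definition by Euclidean or Zariski closure \cite[\S3.2]{DL25}.

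\begin{theorem}\label{thm:closed}
For all $f\in\IC\langle X\rangle$, the number $\sk(f)$ is bounded by a fixed polynomial in $n$ and $\underline{\sk}(f)$.
\end{theorem}

If $\VSKEW$ denotes the class of families with noncommutative skew circuits of polynomial size, this says
\[
\overline{\VSKEW}=\VSKEW .
\]
For commuting variables, skew circuits define the class VBP \cite{MP08}, and the corresponding equality is a central open question.

Our arguments need linearity. They do not settle equivalence of general unambiguous grammars, nor closure of general noncommutative circuits.

\subsection*{Structure of the paper}

Section~\ref{sec:quotients} expresses the quotients of a series linearly in terms of $g$. Section~\ref{sec:certificate} derives a finite certificate for $f=0$, from which Section~\ref{sec:short} deduces Theorems~\ref{thm:short} and~\ref{thm:ptime}. Sections~\ref{sec:rescale} and~\ref{sec:closed} prove Theorem~\ref{thm:closed}.

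\section{Related work}

The closest earlier results concern multitape automata. A linear grammar that prints a special marker at the center of each word is a two-tape automaton. Harju and Karhum\"aki \cite{HK91} decided multiplicity equivalence of multitape automata by linear algebra over a division ring. Worrell \cite{Wor13} used matrix substitutions to obtain short witnesses and a randomized polynomial-time algorithm for a fixed number of tapes. Arvind, Chatterjee, and Mukhopadhyay \cite{ACM24} made this deterministic. We borrow the use of division rings and matrix substitutions from these works. Their results do not cover unmarked centers. For instance, the rules $i\to y\,i$ and the rules $i\to i\,y$ both generate all words, but they give different two-tape automata.

Equivalence is decidable for deterministic pushdown automata \cite{Sen01}, and is in coNP if they make a fixed number of turns \cite{Sen03}. Unambiguous linear languages need not be deterministic, as the palindromes show. Multiplicity equivalence of grammars for letter-bounded languages is treated in \cite{BCNSW23}.

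Lower bounds for noncommutative skew circuits were proved in \cite{LMS16}. Deterministic identity tests were known for ABPs \cite{RS05} and for sums of constantly many circuits with a unique parse tree \cite{LLS19}. A skew circuit can have exponentially many parse trees. For debordering results in general, see the survey \cite{DL25}.

Three further ingredients have earlier sources. Comparing the order of a determinant with its degree is the method of Shidlovskii's lemma \cite{Shi89}. The linear-algebraic form of rescaling in Lemma~\ref{lem:rescale} is essentially Hirai's \cite{Hir19}. Removing inverses by expanding around a matrix point follows Hrube\v{s} and Wigderson \cite{HW15}.

\section{Preliminaries}

We write $\emptyset$ for the empty word. The \emph{quotient} $h/w$ of a series $h$ by a word $w$ is defined by $(h/w)[u]=h[uw]$. Then $h/(yw)=(h/w)/y$, and
\begin{equation}\label{eq:expand}
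h=h[\emptyset]+\sum_{y\in X}(h/y)\,y .
\end{equation}

\paragraph{Normal form.} Take a linear context-free grammar in the usual sense, with finitely many derivations per word, and remove useless nonterminals. Add nonterminals so that each rule prints at most one letter and the terminal rules print none. This gives \eqref{eq:grammar} with an additional term $\Gamma g$ for the chain rules $i\to j$. These rules form no cycle, so $\Gamma$ is nilpotent, and multiplication by $(I-\Gamma)^{-1}$ removes the term. All of this takes polynomial time. Applied to a skew circuit, with one nonterminal per gate and one for the constant $1$, it yields an acyclic grammar. Conversely, an acyclic grammar of size $s$ is a skew circuit of size $O(ns^2)$.

\paragraph{Realizations.} A \emph{pencil} is a matrix $\Lambda=\Lambda_0+\sum_y y\Lambda_y$ with constant $\Lambda_0,\Lambda_y$. A \emph{realization of size $t$} of a matrix $P$ of series is an expression $P=a\Lambda^{-1}b$, where $a,b$ are constant and $\Lambda$ is a $t\times t$ pencil with $\Lambda_0$ invertible. Put
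\[
\Lambda^+=\begin{pmatrix}\Lambda&b\\a&0\end{pmatrix}.
\]
Let $B=(B_y)$ be a tuple of $N\times N$ matrices with $\Lambda(B)$ invertible. The Schur complement gives
\begin{equation}\label{eq:schur}
\rk\,\Lambda^+(B)=tN+\rk\,P(B),\qquad
\det\Lambda^+(B)=\pm\det\Lambda(B)\cdot\det P(B),
\end{equation}
the latter for square $P$. Sizes of realizations add under sums and products. If $P$ is square with invertible constant term, then $-P^{-1}$ is the lower right block of $(\Lambda^+)^{-1}$, so $P^{-1}$ has a realization with pencil $\Lambda^+$. By the geometric series, each homogeneous component of an entry of $P$ has an ABP of width $t$.

\paragraph{Reading coefficients.} For a word $u=u_1\cdots u_j$ and a size $N>j$, let $E^u_y$ be the $N\times N$ matrix with ones at the positions $(i,i+1)$ with $u_i=y$, and zeros elsewhere. These matrices are strictly upper triangular, so they can be substituted into any series $h$, and
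\begin{equation}\label{eq:shift}
h(E^u)_{1,j+1}=h[u].
\end{equation}

\paragraph{Generic matrices.} Let $A=(A_y)$ be $N\times N$ matrices whose entries are independent commuting indeterminates, and let $\IF(A)$ be the field they generate. We use two published results.

\begin{theorem}[Amitsur, see {\cite[\S3.2]{Row80}}]\label{thm:amitsur}
Let $\IF$ be infinite. Every nonzero element of the $\IF$-algebra generated by the $A_y$ is invertible in $\Mat_N(\IF(A))$. The quotients $h_1h_2^{-1}$ of elements of this algebra form a division ring $\cD_N$.
\end{theorem}

By Gaussian elimination, a matrix of rank $k$ over $\cD_N$ has rank $kN$ over $\IF(A)$. If $P$ is a pencil or has a realization, then $P(A)$ is a matrix over $\cD_N$, and we write $\rk_NP$ for its rank over $\cD_N$.

\begin{theorem}[\cite{FR04,DM17,GGOW20,IQS18}]\label{thm:ncrank}
Let $\Lambda$ be a pencil.
\begin{enumerate}
\item[(a)] For all large $N$, the number $\rk_N\Lambda$ has the same value, the \emph{noncommutative rank}. Over $\IQ$ and over finite fields it can be computed in deterministic polynomial time.
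\item[(b)] Let $\IF=\IC$ and let $\Lambda$ be $m\times m$. Either $\Lambda(A)$ is invertible for all $N\ge m$, or there are $U,V\in\GL_m(\IC)$ such that $U\Lambda V$ has an $i\times j$ block of zeros with $i+j>m$.
\end{enumerate}
\end{theorem}

The references state this for homogeneous pencils. To pass to our form, give $\Lambda_0$ its own generic matrix and multiply by the inverse of that matrix. Ranks do not change under field extension, so in proofs we may assume that $\IF$ is infinite.

\section{Quotients are linear in the nonterminals}\label{sec:quotients}

Fix a linear grammar of size $s$ that computes $f$, with $\alpha\neq0$. Solving for the left rules turns \eqref{eq:grammar} into
\begin{equation}\label{eq:solved}
g=S\beta+\sum_{y}SR_y\,g\,y,\qquad\text{where } S=\Big(I-\sum_y yL_y\Big)^{-1}.
\end{equation}
For each word $w$, define a row $p_w$ of $s$ series and a series $r_w$ by
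\[
p_\emptyset=\alpha,\qquad r_\emptyset=0,\qquad
p_{yw}=p_wSR_y,\qquad r_{yw}=(p_wS\beta+r_w)/y .
\]

\begin{lemma}\label{lem:quotient}
For every word $w$,
\begin{align}
f/w&=p_w\,g+r_w,\label{eq:quotient}\\
p_wS\beta+r_w&=f[w]+\sum_y r_{yw}\,y.\label{eq:rest}
\end{align}
\end{lemma}
\begin{proof}
Equation \eqref{eq:quotient} holds for $w=\emptyset$. If it holds for $w$, then \eqref{eq:solved} gives
\[
f/w=(p_wS\beta+r_w)+\sum_y p_{yw}\,g\,y .
\]
The quotient by $y$ is \eqref{eq:quotient} for $yw$. Comparing constant terms shows that $p_wS\beta+r_w$ has constant term $f[w]$. Now \eqref{eq:rest} is \eqref{eq:expand} for this series.
\end{proof}

The series $g$ need not have any realization. The next lemma shows that its coefficients in \eqref{eq:quotient} have small ones.

\begin{lemma}\label{lem:realization}
The row $(p_w\mid r_w)$ has a realization of size $s(|w|+1)$, computable in polynomial time. If the grammar is acyclic, then its pencil is upper triangular with ones on the diagonal.
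\end{lemma}
\begin{proof}
For $w=\emptyset$ take $\Lambda=I_s$. Otherwise let $v_0=\emptyset,v_1,\dots,v_k=w$ be the suffixes of $w$, with $v_j=y_jv_{j-1}$, and put
\[
\mathbf u=(p_{v_0}S\mid\dots\mid p_{v_k}S).
\]
Let $\Lambda$ be block bidiagonal, with $I-\sum_yyL_y$ on the diagonal and $-R_{y_j}$ in block $(j-1,j)$. The recursion for $p$ says that $\mathbf u\Lambda=a$, where $a=(\alpha\mid0\mid\dots\mid0)$. The constant term $\Lambda_0$ is invertible, so $\mathbf u=a\Lambda^{-1}$. Taking quotients in $\mathbf u\Lambda=a$ gives
\[
\mathbf u/y=-\mathbf u\,\Lambda_y\Lambda_0^{-1}.
\]
Hence the space of all series $\mathbf ub$, for constant columns $b$, is closed under quotients. It contains the entries of $p_w$ and all $p_{v_j}S\beta$. By induction on $j$ it contains all $r_{v_j}$. The required columns $b$ come from $O(k)$ multiplications by the matrices above.
\end{proof}

For a finite set $W$ of words, let $p_W$ be the matrix with rows $p_w$ and $r_W$ the column with entries $r_w$, for $w\in W$. Put $P_W=(p_W\mid r_W)$. Taking the direct sum of the pencils, we see that $P_W$ and all its submatrices have realizations of size
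\begin{equation}\label{eq:mu}
\mu(W)=s\sum_{w\in W}(|w|+1).
\end{equation}

\section{A finite certificate for zeroness}\label{sec:certificate}

Fix $N$ and put $\IL=\IF(A)((\eps))$. The substitution $y\mapsto\eps A_y$ maps series to $N\times N$ matrices over $\IF(A)[[\eps]]$. The matrices $\eps A_y$ are again generic, so we may regard $\cD_N$ as the division ring that they generate inside $\Mat_N(\IL)$. In this section and the next, series and letters inside matrix equations stand for their values under this substitution.

\begin{definition}
A set $W$ of words is a \emph{frame} for $N$ if $\emptyset\in W$ and
\[
\rk_N\,p_W=\rk_N\,p_{W\cup\{yw\}}=|W|\qquad\text{for all } w\in W,\ y\in X.
\]
\end{definition}

A frame is found greedily. Start with $W=\{\emptyset\}$, and add a word $yw$ with $w\in W$ whenever this increases the rank of $p_W$. There are only $s$ columns, so the process ends with $|W|\le s$. The $j$-th word has length at most $j-1$. Hence every set $W'=W\cup\{yw\}$ with $w\in W$ consists of words of length at most $s$, and
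\begin{equation}\label{eq:mubound}
\mu(W')\le\tfrac12s(s+1)(s+2).
\end{equation}

\begin{proposition}\label{pro:certificate}
Let $W$ be a frame for $N$. Suppose that for all $w\in W$ and $y\in X$
\[
f[w]=0\qquad\text{and}\qquad\rk_N\,P_{W\cup\{yw\}}=|W|.
\]
Then $f(\eps A)=0$.
\end{proposition}
\begin{proof}
We construct a column $z$ that satisfies the relations which $g$ would satisfy if $f$ were zero, and then compare $z$ with $g$.

The matrix $p_W$ has full row rank over $\cD_N$. So there is $z\in\cD_N^s$ with $p_wz+r_w=0$ for all $w\in W$. By the rank hypothesis, each row $(p_{yw}\mid r_{yw})$ with $w\in W$ is a left linear combination of the rows of $P_W$. Therefore $p_{yw}z+r_{yw}=0$ as well.

Consider the $\IL$-linear map
\[
\Theta:\Mat_N(\IL)^s\to\Mat_N(\IL)^s,\qquad \Theta(x)=x-\sum_ySR_y\,x\,y .
\]
Its matrix has no poles in $\eps$ and is the identity at $\eps=0$, so $\Theta$ is invertible. By \eqref{eq:solved} we have $\Theta(g)=S\beta$. For $w\in W$ and any $x$,
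\begin{equation}\label{eq:theta}
p_w\Theta(x)=p_wx-\sum_yp_{yw}\,x\,y .
\end{equation}
Let $Z=\{x\mid p_Wx=0\}$. Each $p_{yw}$ in \eqref{eq:theta} is a left linear combination of the rows of $p_W$, so $\Theta(Z)\subseteq Z$. Since $Z$ has finite dimension over $\IL$ and $\Theta$ is injective, $\Theta(Z)=Z$.

For $w\in W$, equations \eqref{eq:theta} and \eqref{eq:rest} give
\[
p_w\Theta(z)=-r_w+\sum_yr_{yw}\,y=p_wS\beta-f[w]=p_w\Theta(g).
\]
Thus $\Theta(g-z)\in Z$, and so $g-z\in Z$. Taking $w=\emptyset$ yields $f=p_\emptyset g=p_\emptyset z=-r_\emptyset=0$.
\end{proof}

\section{Inequivalent linear grammars differ on a short word}\label{sec:short}

If the rank hypothesis of Proposition~\ref{pro:certificate} fails, the failure limits how well $f$ can approximate zero.

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Let $\ell$ be the length of a shortest word with a nonzero coefficient. We may assume $\ell>s$. Put $N=\ell+1$. By \eqref{eq:shift}, the degree $\ell$ component of $f$ does not vanish on $N\times N$ matrices, so $f(\eps A)\ne0$.

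Let $W$ be a greedy frame for $N$. Its words are shorter than $\ell$, so their coefficients vanish. By Proposition~\ref{pro:certificate} there is a set $W'=W\cup\{yw\}$ with $w\in W$ such that, for $k=|W'|$,
\[
\rk_N\,P_{W'}=k,\qquad\rk_N\,p_{W'}=k-1 .
\]
View $P_{W'}$ as a scalar matrix over $\IF(A)[[\eps]]$. It has $kN$ linearly independent rows. Choose a nonzero $kN\times kN$ minor $\Delta$. We bound its order in $\eps$ from both sides.

\emph{Upper bound.} Let $P_{W'}=a\Lambda^{-1}b$ be a realization of size $\mu=\mu(W')$. By the Schur complement, $\Delta\cdot\det\Lambda(\eps A)$ is, up to sign, a minor of $\Lambda^+(\eps A)$. Only $\mu N$ rows of that matrix involve $\eps$, and they are affine in $\eps$. So the minor is a nonzero polynomial in $\eps$ of degree at most $\mu N$. Since $\det\Lambda(\eps A)$ has order $0$, the order of $\Delta$ is at most $\mu N$.

\emph{Lower bound.} Let $q$ be the column of the quotients $f/v$ for $v\in W'$. Its entries are divisible by $\eps^{\ell-s}$. By \eqref{eq:quotient},
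\[
P_{W'}=(p_{W'}\mid q)\begin{pmatrix}I&-g\\0&1\end{pmatrix}.
\]
The second factor has no poles. By the Cauchy--Binet formula, $\Delta$ is an $\IF(A)[[\eps]]$-linear combination of $kN\times kN$ minors of $(p_{W'}\mid q)$. The scalar rank of $p_{W'}$ is only $(k-1)N$, so each nonzero such minor uses all $N$ scalar columns of $q$. Hence $\Delta$ has order at least $(\ell-s)N$.

The factor $N$ cancels, and we get $\ell\le s+\mu$. Now apply \eqref{eq:mubound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ptime}]
It suffices to decide whether one grammar computes $f=0$. This is trivial if $\alpha=0$. Otherwise, by Lemma~\ref{lem:realization}, equation \eqref{eq:schur}, and Theorem~\ref{thm:ncrank}(a), we can compute the values of $\rk_N\,p_W$ and $\rk_N\,P_W$ for large $N$ in time polynomial in the input size and $\mu(W)$.

Run the greedy procedure with these values. It returns a set $W$ that is a frame for all large $N$. Then test the hypotheses of Proposition~\ref{pro:certificate}, again with the ranks for large $N$. The coefficient $f[w]$ is the constant term of $p_w\beta+r_w$, so it can be read from the realization. Answer ``zero'' if and only if all tests pass. Altogether we compute $O(ns^2)$ noncommutative ranks of pencils of size $O(s^3)$.

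If all tests pass, then $f(\eps A)=0$ for all large $N$, and $f=0$ by \eqref{eq:shift}. Conversely, let $f=0$. Then all $f[w]$ vanish, and $r_{W'}=-p_{W'}g$ for every $W'$ by \eqref{eq:quotient}. So $P_{W'}$ and $p_{W'}$ have the same scalar rank for every $N$, and all tests pass.
\end{proof}

\section{Rescaling pencils}\label{sec:rescale}

From now on the grammar itself depends on $\eps$. The ground field is $\IK=\IC((\eps))$, and we substitute $y\mapsto A_y$ without scaling. Let $\val$ be the order in $\eps$. The valuation of a polynomial in $\IK[A]$ is the least valuation of a coefficient. This extends to a valuation on $\IK(A)$, whose valuation ring $\cO$ has residue field $\IC(A)$. We call a matrix or series \emph{integral} if all its coefficients have valuation at least $0$.

The following lemma plays the role of the rescaling procedure in \cite[\S4]{BIMPS20}. There, a cut that consists of edges divisible by $\eps$ allows one more division by $\eps$. Here a block of entries divisible by $\eps$ takes the place of the cut.

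\begin{lemma}\label{lem:rescale}
Let $\Lambda$ be an $m\times m$ pencil over $\IK$ such that $\Lambda(A)$ is invertible for some matrix size $N_0$. There is an integer $\delta$ with the following properties.
\begin{enumerate}
\item[(a)] For every size $N$ we have $\val\det\Lambda(A)\ge N\delta$.
\item[(b)] For every size $N\ge m$ we have $\val\det\Lambda(B)=N\delta$ for all $B$ in a nonempty Zariski-open subset of $\Mat_N(\IC)^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiply $\Lambda$ by a power of $\eps$ to make it integral. Suppose that $\Lambda|_{\eps=0}$ falls under the second alternative of Theorem~\ref{thm:ncrank}(b). After constant row and column operations, $\Lambda$ has an $i\times j$ block divisible by $\eps$, with $i+j>m$. Divide the $i$ rows of the block by $\eps$, and multiply the $m-j$ columns outside the block by $\eps$. The pencil stays integral. At size $N_0$, the nonnegative integer $\val\det\Lambda(A)$ drops by $N_0(i+j-m)>0$.

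This can happen only finitely often. We end with $U,V\in\GL_m(\IK)$ such that, for the original $\Lambda$, the pencil $U\Lambda V$ is integral and its reduction at $\eps=0$ is invertible on generic matrices of every size $N\ge m$. Both claims follow with $\delta=-\val\det(UV)$.
\end{proof}

We also need to choose bases without creating poles. Let $\cD_N$ be the division ring over $\IK$, and put $\cV=\cD_N\cap\Mat_N(\cO)$.

\begin{lemma}\label{lem:basis}
Every finite family of rows in $\cD_N^{1\times s}$ has a left linearly independent subfamily such that all members of the family are left $\cV$-linear combinations of it.
\end{lemma}
\begin{proof}
First we show that each nonzero element of $\cD_N$ lies in $\eps^e\,\GL_N(\cO)$ for some integer $e$. It suffices to treat an element $h$ of the $\IK$-algebra generated by the $A_y$. Write $h=\sum_i\kappa_ih_i$ with $\kappa_i\in\IK$, where the $h_i$ lie in the $\IC$-algebra generated by the $A_y$ and are linearly independent over $\IC$. Let $e=\min_i\val\,\kappa_i$. Then $\eps^{-e}h$ is integral and its reduction is a nonzero element of that $\IC$-algebra. The reduction is invertible by Theorem~\ref{thm:amitsur}, so $\eps^{-e}h\in\GL_N(\cO)$.

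Now take a minimal subfamily that generates the same left $\cV$-module as the whole family. Suppose it satisfies a nontrivial linear relation. Multiply the relation from the left by the inverse of a nonzero coefficient with the least exponent $e$. This writes one row as a $\cV$-linear combination of the others, which contradicts minimality.
\end{proof}

\section{Noncommutative skew circuits are closed}\label{sec:closed}

We prove Theorem~\ref{thm:closed}. Let an acyclic grammar of size $s$ over $\IK$ compute an integral polynomial $f'$ with $f'|_{\eps=0}=f$. The degree $d$ component of $f'$ has an acyclic grammar of size $s(d+1)$, with one copy of each nonterminal per degree. We can treat the at most $s$ components separately. So we assume that $f'\neq 0$ is homogeneous of degree $d<s$. The notation of Section~\ref{sec:quotients} now refers to $f'$. All $p_w$ and $r_w$ are polynomials.

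The plan is to replace the nonterminals $g$, which can have poles, by a few quotients $f'/w$, which cannot. The relations between these quotients involve inverses, and we expand them around a complex matrix point that creates no new poles. Put
\[
N=s^3+s,\qquad N'=N(d+1).
\]

\subsection*{Choosing the quotients}

For $0\le k\le d$, apply Lemma~\ref{lem:basis} at size $N'$ to the rows $p_w(A)$ with $|w|=k$. This gives a set $W_k$ of at most $s$ words of length $k$, with $W_0=\{\emptyset\}$. Choose a set $J_k$ of $|W_k|$ columns such that the corresponding square submatrix $H_k$ of $p_{W_k}$ is invertible over $\cD_{N'}$. Let $p_w'$ be the part of $p_w$ in the columns $J_k$. For $|w|=k$ we then have, at size $N'$,
\begin{equation}\label{eq:generic}
p_w(A)=c_w(A)\,p_{W_k}(A),\qquad\text{where } c_w(A)=p'_w(A)H_k(A)^{-1}\text{ is integral.}
\end{equation}
If $W_k$ is empty, then $c_w$ is the empty row and all conditions on $H_k$ below are void.

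By \eqref{eq:mu}, $H_k$ has a realization of size at most $s^3$. Its pencil $\Lambda$ is triangular with ones on the diagonal. So $\Lambda^+$ has size at most $N$, and by \eqref{eq:schur} its determinant equals $\pm\det H_k$ at every matrix point. Apply Lemma~\ref{lem:rescale} to these pencils $\Lambda^+$. We obtain integers $\delta_k$ and one tuple $B\in\Mat_N(\IC)^n$ such that for all $k$
\begin{equation}\label{eq:point}
\val\det H_k(B)=N\delta_k,\qquad\val\det H_k(A)\ge N'\delta_k\ \text{ at size }N'.
\end{equation}

\subsection*{Expanding around $B$}

Define the homomorphism
\[
\varphi:\IK\langle X\rangle\to\Mat_N(\IK\langle\langle X\rangle\rangle),\qquad y\mapsto B_y+yI_N,
\]
and apply it to matrices entry by entry. The constant term of $\varphi(H_k)$ is the invertible matrix $H_k(B)$. So for $|w|=k$ we can define the matrices of series
\[
C_w=\varphi(p'_w)\,\varphi(H_k)^{-1},\qquad T_w=\varphi(r_w)-C_w\,\varphi(r_{W_k}).
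\]
Write $\equiv$ for equality up to terms of degree greater than $d$, and $f'/W_k$ for the column of the quotients $f'/v$ with $v\in W_k$.

\begin{claim}\label{cla:integral}
Let $|w|=k\le d$. In $C_w$ and $T_w$, all coefficients of words of length at most $d$ are integral, and
\begin{equation}\label{eq:relation}
\varphi(f'/w)\equiv C_w\,\varphi(f'/W_k)+T_w .
\end{equation}
\end{claim}
\begin{proof}
Let $u$ be a word of length at most $d$. Take the matrices $E^u_y$ of size $d+1$, and put
\[
B'_y=B_y\otimes I_{d+1}+I_N\otimes E^u_y .
\]
Substituting $y\mapsto E^u_y$ turns $\varphi(h)$ into $h(B')$. The matrix $H_k(B')$ is block triangular with $d+1$ diagonal blocks $H_k(B)$. So it is invertible, and its determinant has valuation $N'\delta_k$. The substitution therefore turns $C_w$ into $c_w(B')$.

Write $c_w(A)=Q(A)/\det H_k(A)$ with a polynomial matrix $Q$. By \eqref{eq:generic} and \eqref{eq:point}, all coefficients of $Q$ have valuation at least $N'\delta_k$. The entries of $B'$ are complex numbers, so $c_w(B')$ is integral. The identity in \eqref{eq:generic} also specializes to $B'$. By \eqref{eq:shift}, the coefficient of $u$ in $C_w$ is integral, and the coefficients of $u$ in $\varphi(p_w)$ and $C_w\varphi(p_{W_k})$ agree.

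As $u$ was arbitrary, $\varphi(p_w)\equiv C_w\varphi(p_{W_k})$. Using \eqref{eq:quotient} twice,
\[
\varphi(f'/w)\equiv C_w\,\varphi(p_{W_k}g)+\varphi(r_w)
=C_w\big(\varphi(f'/W_k)-\varphi(r_{W_k})\big)+\varphi(r_w),
\]
which is \eqref{eq:relation}. Up to degree $d$, all terms of \eqref{eq:relation} other than $T_w$ are integral. Hence so is $T_w$.
\end{proof}

Let $\bar C_w$ and $\bar T_w$ arise from $C_w$ and $T_w$ by truncating at degree $d$ and setting $\eps=0$.

\begin{claim}\label{cla:abp}
Every homogeneous component of every entry of $\bar C_w$ and $\bar T_w$ has an ABP over $\IC$ of width $O(s^6)$.
\end{claim}
\begin{proof}
The matrices $p'_w$, $H_k$, $r_w$, and $r_{W_k}$ have realizations of size at most $s^3$, with unitriangular pencils. Applying $\varphi$ keeps the constant terms of these pencils invertible and multiplies their sizes by $N$. We then use one inversion and a constant number of sums and products. So $C_w$ and $T_w$ have realizations of size $O(s^3N)=O(s^6)$ over $\IK$, and the homogeneous components of their entries have ABPs of that width.

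By Nisan's theorem \cite{Nis91}, the least ABP width of a homogeneous polynomial is the largest rank among its matrices of coefficients indexed by prefixes and suffixes of fixed lengths. These ranks cannot grow when we set $\eps=0$.
\end{proof}

\subsection*{The circuit}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Set $\eps=0$ in \eqref{eq:relation} and combine it with \eqref{eq:expand}. For $k<d$ and $w\in W_k$ this gives
\[
\varphi(f/w)\equiv f[w]\,I_N+\sum_{y\in X}\big(\bar C_{yw}\,\varphi(f/W_{k+1})+\bar T_{yw}\big)\,(B_y+yI_N).
\]
For $w\in W_d$, the matrix $\varphi(f/w)$ is constant. We use this recursion for $k=d-1,\dots,0$ to compute the homogeneous components of degree at most $d$ of all entries of all $\varphi(f/w)$ with $w\in W_k$.

Apart from linear combinations, the recursion multiplies known polynomials by a letter from the right, or by an ABP of Claim~\ref{cla:abp} from the left. The latter is done one layer at a time, starting with the last layer, and so it uses only skew products. The components of $\bar T_{yw}$ are ABPs themselves. There are polynomially many such operations in $n$ and $s$, and each takes polynomially many gates.

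For $k=0$ we obtain the degree $d$ component of $\varphi(f)$. Since $f$ is homogeneous of degree $d$, this component is $f\cdot I_N$. Thus $f$ has a skew circuit, and hence an acyclic linear grammar, of size polynomial in $n$ and $s$.
\end{proof}

\begin{thebibliography}{BCNSW23}\small

\bibitem[ACM24]{ACM24} V.~Arvind, A.~Chatterjee, and P.~Mukhopadhyay. Trading determinism for noncommutativity in Edmonds' problem. \emph{FOCS}, 2024.

\bibitem[BB74]{BB74} B.~S. Baker and R.~V. Book. Reversal-bounded multipushdown machines. \emph{J. Comput. Syst. Sci.} 8, 1974.

\bibitem[BCNSW23]{BCNSW23} N.~Balaji, L.~Clemente, K.~Nosan, M.~Shirmohammadi, and J.~Worrell. Multiplicity problems on algebraic series and context-free grammars. \emph{LICS}, 2023.

\bibitem[BIMPS20]{BIMPS20} M.~Bl\"aser, C.~Ikenmeyer, M.~Mahajan, A.~Pandey, and N.~Saurabh. Algebraic branching programs, border complexity, and tangent spaces. \emph{CCC}, 2020.

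\bibitem[DL25]{DL25} P.~Dutta and V.~Lysikov. Recent advances in debordering methods. arXiv:2510.13049, 2025.

\bibitem[DM17]{DM17} H.~Derksen and V.~Makam. Polynomial degree bounds for matrix semi-invariants. \emph{Adv. Math.} 310, 2017.

\bibitem[FJKW14]{FJKW14} V.~Forejt, P.~Jan\v{c}ar, S.~Kiefer, and J.~Worrell. Language equivalence of probabilistic pushdown automata. \emph{Inf. Comput.} 237, 2014.

\bibitem[FR04]{FR04} M.~Fortin and C.~Reutenauer. Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank. \emph{S\'em. Lothar. Combin.} 52, 2004.

\bibitem[GGOW20]{GGOW20} A.~Garg, L.~Gurvits, R.~Oliveira, and A.~Wigderson. Operator scaling: theory and applications. \emph{Found. Comput. Math.} 20, 2020.

\bibitem[Hir19]{Hir19} H.~Hirai. Computing the degree of determinants via discrete convex optimization on Euclidean buildings. \emph{SIAM J. Appl. Algebra Geom.} 3, 2019.

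\bibitem[HK91]{HK91} T.~Harju and J.~Karhum\"aki. The equivalence problem of multitape finite automata. \emph{Theor. Comput. Sci.} 78, 1991.

\bibitem[HW15]{HW15} P.~Hrube\v{s} and A.~Wigderson. Non-commutative arithmetic circuits with division. \emph{Theory Comput.} 11, 2015.

\bibitem[IQS18]{IQS18} G.~Ivanyos, Y.~Qiao, and K.~V. Subrahmanyam. Constructive non-commutative rank computation is in deterministic polynomial time. \emph{Comput. Complexity} 27, 2018.

\bibitem[LLS19]{LLS19} G.~Lagarde, N.~Limaye, and S.~Srinivasan. Lower bounds and PIT for non-commutative arithmetic circuits with restricted parse trees. \emph{Comput. Complexity} 28, 2019.

\bibitem[LMS16]{LMS16} N.~Limaye, G.~Malod, and S.~Srinivasan. Lower bounds for non-commutative skew circuits. \emph{Theory Comput.} 12, 2016.

\bibitem[MP08]{MP08} G.~Malod and N.~Portier. Characterizing Valiant's algebraic complexity classes. \emph{J. Complexity} 24, 2008.

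\bibitem[Nis91]{Nis91} N.~Nisan. Lower bounds for non-commutative computation. \emph{STOC}, 1991.

\bibitem[Row80]{Row80} L.~H. Rowen. \emph{Polynomial Identities in Ring Theory}. Academic Press, 1980.

\bibitem[RS05]{RS05} R.~Raz and A.~Shpilka. Deterministic polynomial identity testing in non-commutative models. \emph{Comput. Complexity} 14, 2005.

\bibitem[Sch61]{Sch61} M.-P. Sch\"utzenberger. On the definition of a family of automata. \emph{Inf. Control} 4, 1961.

\bibitem[S\'en01]{Sen01} G.~S\'enizergues. $L(A)=L(B)$? Decidability results from complete formal systems. \emph{Theor. Comput. Sci.} 251, 2001.

\bibitem[S\'en03]{Sen03} G.~S\'enizergues. The equivalence problem for $t$-turn DPDA is co-NP. \emph{ICALP}, 2003.

\bibitem[Shi89]{Shi89} A.~B. Shidlovskii. \emph{Transcendental Numbers}. De Gruyter, 1989.

\bibitem[Tze92]{Tze92} W.-G. Tzeng. A polynomial-time algorithm for the equivalence of probabilistic automata. \emph{SIAM J. Comput.} 21, 1992.

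\bibitem[Wor13]{Wor13} J.~Worrell. Revisiting the equivalence problem for finite multitape automata. \emph{ICALP}, 2013.

\end{thebibliography}

\end{document}
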